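\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{propdef}[theorem]{Proposition-Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Secant Lines and Higher Normality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Severi showed that the Veronese surface is the only smooth surface in $\PP^4$ that is not linearly normal. Peskine and Van de Ven conjectured that the Palatini scroll is the only smooth threefold in $\PP^5$ that is not quadratically normal.

We prove their conjecture. More generally, we show that a smooth complex $n$-fold in $\PP^{n+2}$ is $k$-normal for every $k\le n-1$, with just these two exceptions. This settles Zak's conjecture on $k$-normality in codimension 2, including the boundary cases. In higher codimension we obtain the range Zak predicted whenever the $(k+1)$-secant lines fill the ambient space.

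The main tool is a graded algebra attached to the secant lines through a general point.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subset\PP^r$ be an irreducible complex projective variety of dimension $n$ and codimension $e\ge2$. It is called \emph{$k$-normal} if every section of $\cO_X(k)$ is the restriction of a form of degree $k$, that is, if $H^1(\cI_X(k))=0$. A line is \emph{$j$-secant} to $X$ if it contains a subscheme of $X$ of length $j$.

Complete intersections of positive dimension are $k$-normal for all $k$, and smooth varieties of small codimension are expected to resemble them. The case $k=1$ is understood. Zak \cite{Z} proved that a smooth $X$ is linearly normal if $n>2(e-1)$, and that when equality holds the only exceptions are the projections of the four Severi varieties. The first of these is the Veronese surface in $\PP^4$, characterized in this way by Severi \cite{Se}.

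Much less is known for $k\ge2$. The basic example is a \emph{Palatini scroll}, a smooth threefold of degree 7 in $\PP^5$ with a resolution
$$0\to\cO^4\to\Omega^1_{\PP^5}(2)\to\cI_X(4)\to0,$$
so that $H^1(\cI_X(2))=\CC$. See \cite{Sch, DMS} for the following two conjectures and their history.

\begin{conjecture}[Peskine, Van de Ven]\label{PV}
The Palatini scrolls are the only smooth threefolds in $\PP^5$ that are not $2$-normal.
\end{conjecture}

\begin{conjecture}[Zak]\label{Zak}
If $X$ is smooth and $n>(k+1)(e-1)$, then $X$ is $k$-normal.
\end{conjecture}

Zak also asked for a list of the exceptions when $n=(k+1)(e-1)$. Our main result proves Conjecture~\ref{PV}, and in codimension 2 it proves Conjecture~\ref{Zak} and supplies the list:

\begin{theorem}\label{main}
Let $X\subset\PP^{n+2}$ be a smooth variety of dimension $n\ge2$, and let $1\le k\le n-1$. Then $X$ is $k$-normal unless either:
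\begin{enumerate}
\item $n=2$, $k=1$ and $X$ is the Veronese surface; or
\item $n=3$, $k=2$ and $X$ is a Palatini scroll.
\end{enumerate}
\end{theorem}

In any codimension, Theorem~\ref{filling} proves Conjecture~\ref{Zak} for varieties whose $(k+1)$-secant lines fill $\PP^r$. We do not know how to remove this hypothesis when $e\ge3$, and we do not treat Zak's companion conjecture on the higher cohomology of $\cI_X$.

Peternell, Le Potier and Schneider \cite{PLS} obtained 2-normality in small codimension from vanishing theorems. In codimension 2 the best earlier general bound we know is that of Alzati and Ottaviani \cite{AO}, which reaches $k$ about $n/4$. The use of $(k+1)$-secant lines through a point to prove $k$-normality is due to Ran \cite{R2}. It was extended by Brandigi \cite{B}, who obtained the conclusion of Theorem~\ref{filling} for smooth $X$ under a lower bound on $n$ that is quadratic in $k$. De Poi, Mezzetti and Sierra \cite{DMS} showed that a threefold in $\PP^5$ that is not 2-normal has a reducible triple curve.

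Our approach resembles an argument of Eisenbud, Huneke and Ulrich \cite{EHU}. They study the high powers of an ideal on a residual intersection that is a general fiber of the associated map. There the module becomes a graded algebra whose degree 0 part is a product of fields, and the factors can be examined one at a time. We work with the module $\bigoplus_kH^0(\cO_X(k))$, taking as general fiber the scheme of $(k+1)$-secant lines through a general point $o$. A section of $\cO_X(k)$ yields an element of degree 0 in the algebra of this fiber, and hence a number $P(o)$ for each component. Working with one component, we never need to know that the fiber is connected.

In \cite{EHU} a hypothesis of linear presentation forces the components to be linear spaces. Here we use the Taylor expansion of $P$: if the section does not extend, then the term of order $k+1$ defines a hypersurface that is singular along the component. For a threefold this leaves only lines, conics and rational normal quartics, and Section~\ref{threefolds} deduces Conjecture~\ref{PV} from this.

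\section{The algebra of the secant lines through a point}

We write $H$ for the hyperplane class, $d$ for the degree of $X$, and $N$ for its normal bundle or a pullback of it. When $X$ is smooth, $K$ is its canonical class.

Fix $o\notin X$, and choose coordinates $z_0,\dots,z_{r-1},y$ with $o=(0:\dots:0:1)$. The lines through $o$ form a $\PP^{r-1}$. An effective divisor $D$ of degree $j$ on such a line $L$, not containing $o$, has an equation $F=y^j+b_1y^{j-1}+\dots+b_j$. Thus the pairs $(L,D)$ form the total space $B$ of $\cO(1)\oplus\dots\oplus\cO(j)$ on $\PP^{r-1}$.

\begin{propdef}\label{algebra}
Suppose that $X$ is locally a complete intersection. Let $Z=Z_j(o)\subset B$ be the scheme of pairs with $D\subset X$, and let $\pi:\Sigma_j(o)\to Z$ be the universal divisor, whose points are the triples $(L,D,x)$ with $x\in D$.
\begin{enumerate}
\item $Z$ is finite over $\PP^{r-1}$, and each of its components has dimension at least $n-(j-1)(e-1)$.
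\item $\pi_*\cO_{\Sigma_j(o)}=\bigoplus_{i=0}^{j-1}\cO_Z(-i)\,y^i$. Thus the pullback of any $s\in H^0(\cO_X(k))$ is uniquely of the form $\sum_{i<j}a_iy^i$ with $a_i\in H^0(\cO_Z(k-i))$.
\item Let $\Gamma\subset Z$ be a closed integral subscheme of positive dimension. On $\Gamma$ the $a_i$ with $i>k$ vanish and $a_k$ is constant. Moreover $\pi^{-1}(\Gamma)$ is connected.
\item On $\Sigma_j(o)$ there is a map $\lambda:\cO(j)\to N$ that vanishes at $(L,D,x)$ if and only if $D+x\subset X$. If $Z$ is smooth of the dimension in $(1)$, then $N_{Z/B}=\pi_*N$, and the natural map $T_{B/\PP^{r-1}}|_Z\to N_{Z/B}$ is $\pi_*\lambda$ up to sign.
\end{enumerate}
\end{propdef}

\begin{proof}
\noindent{\bf (1)} $Z$ is a relative Hilbert scheme of the finite map $X\to\PP^{r-1}$, so it is proper. Its fibers are finite, since a finite subscheme of a line has finitely many subschemes. Near a given $D$, the variety $X$ is defined by $e$ functions $f_1,\dots,f_e$. The universal divisor over $B$ is finite and flat of degree $j$, so the vanishing of the $f_i$ on it amounts to $ej$ equations on $B$. Finally, $r-1+j-ej=n-(j-1)(e-1)$.

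\smallbreak\noindent{\bf (2)} This holds because $F$ is monic.

\smallbreak\noindent{\bf (3)} By (1), $\cO_\Gamma(1)$ is ample. Hence the algebra $\bigoplus_tH^0(\cO_\Gamma(t))$ is zero in negative degrees and is $\CC$ in degree 0. This proves the first assertion, and with (2) it gives $H^0(\cO_{\pi^{-1}(\Gamma)})=\CC$.

\smallbreak\noindent{\bf (4)} On the family of lines over $Z$ every $f\in\cI_X$ is divisible by $F$. Let $\lambda$ be the dual of the map $N^*\to\cO(-j)$ sending $f$ to $f/F$. All the $f_i/F$ vanish at $x$ exactly when $D+x\subset X$.

The derivative of the equations in (1) is a map $T_B|_Z\to\pi_*N$, and it is surjective with kernel $T_Z$ when $Z$ is smooth of codimension $ej$. If we fix $L$ and replace $F$ by $F+\epsilon F'$, then $f_i\equiv-\epsilon F'\cdot(f_i/F)$ modulo the new equation. So on $T_{B/\PP^{r-1}}|_Z=\pi_*\cO(j)$ the derivative is $-\pi_*\lambda$.
\end{proof}

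For general $o$ we use the following case of the main theorem of \cite{GP}.

\begin{theorem}[Gruson, Peskine]\label{GPthm}
Suppose that $X$ is smooth of codimension $2$ and that $o$ is general. Then $Z_j(o)$ and $\Sigma_j(o)$ are empty or smooth of pure dimension $n+1-j$. The pairs with $D$ nonreduced form a set of dimension at most $n-j$, which is empty if $j>n$.
\end{theorem}

The theorem is stated in \cite{GP} for divisors with an ordering of their points. The ordered scheme is finite, flat and surjective over both $Z_j(o)$ and $\Sigma_j(o)$, so its smoothness implies theirs.

When $\deg D=k+1$, the restriction $H^0(\cO_L(k))\to H^0(\cO_D(k))$ is an isomorphism. For $D\subset X$ and $s\in H^0(\cO_X(k))$ we write $s_{L,D}$ for the form of degree $k$ on $L$ that agrees with $s$ on $D$. It varies algebraically with $(L,D)$. In the notation above it is $\sum a_iy^i$, and its value at $o$ is $a_k$.

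\section{Varieties whose secant lines fill the space}

The following result holds in every codimension.

\begin{theorem}\label{filling}
Suppose that the variety $X\subset\PP^r$ is locally a complete intersection and that its $(k+1)$-secant lines fill $\PP^r$. If $n>(k+1)(e-1)$, then $X$ is $k$-normal.
\end{theorem}

\begin{proof}
Let $s\in H^0(\cO_X(k))$. Consider the projective scheme of triples $(L,D,x)$, where $L$ is a line, $D\subset L\cap X$ has degree $k+1$, and $x\in L$. We claim that
\begin{equation}\label{agree}
s_{L,D}(x)=s(x)\quad\text{whenever }x\in X.
\end{equation}
This is clear if $x\in D$ or $L\subset X$. Otherwise choose $o\in L\setminus X$. The pair $(L,D+x)$ belongs to $Z_{k+2}(o)$, whose components have dimension at least $n-(k+1)(e-1)>0$. By Proposition-Definition~\ref{algebra}(3), the coefficient $a_{k+1}$ vanishes at this pair. Thus $s$ agrees on $D+x$ with a form of degree $k$ on $L$. That form must be $s_{L,D}$, proving \eqref{agree}.

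By hypothesis there is a closed irreducible $r$-dimensional family $Y$ of triples for which $x$ runs over all of $\PP^r$. Map $Y$ to the total space of $\cO_{\PP^r}(k)$ by $(L,D,x)\mapsto s_{L,D}(x)$. The image is irreducible and complete, hence finite and surjective over $\PP^r$. Since $\PP^r$ is normal, the image is defined by a monic equation
$$\xi^\mu+g_1\xi^{\mu-1}+\dots+g_\mu=0,$$
where $g_i$ is a form of degree $ik$. By \eqref{agree}, the only root over a point $x\in X$ is $s(x)$. Therefore $s=-g_1/\mu$ on $X$.
\end{proof}

To remove the hypothesis on secant lines in codimension 2 we need some known results. A smooth $X\subset\PP^{n+2}$ of dimension $n\ge4$ has Picard group generated by $H$ \cite{L}, so $\det N=\cO_X(\nu)$ for an integer $\nu$.

\begin{theorem}\label{known}
Let $X\subset\PP^{n+2}$ be smooth of dimension $n$.
\begin{enumerate}
\item If $n\ge4$ and $\nu\ge n+d/n$, then $X$ is a complete intersection.
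\item If $n\ge4$ and $\nu\le2n$, then $X$ is a complete intersection.
\item If $n=3$ and the $3$-secant lines do not fill $\PP^5$, then $X$ lies on a quadric, and hence is arithmetically Cohen-Macaulay.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) is the theorem of Ran \cite{R1}. (2) is due to Holme and Schneider \cite{HS}, who cover a somewhat larger range. (3) is due to Kwak \cite{K}; a smooth threefold on a quadric is a complete intersection or is linked to a linear space (see \cite{DP}).
\end{proof}

\begin{proposition}\label{fill}
Let $X\subset\PP^{n+2}$ be smooth of dimension $n\ge3$. Either $X$ is arithmetically Cohen-Macaulay or its $n$-secant lines fill $\PP^{n+2}$. In both cases $X$ is $k$-normal for $k\le n-2$.
\end{proposition}

\begin{proof}
The last assertion follows from the first and Theorem~\ref{filling}. For the first we may assume $n\ge4$, by Theorem~\ref{known}(3). Suppose that $Z_n(o)=\emptyset$ for some $o\notin X$. Let $j\le n-1$ be the largest integer with $Z_j(o)\ne\emptyset$. Then $\Sigma_j(o)$ has dimension at least 2, the class $H$ is ample on it, and $\lambda$ is a nowhere vanishing section of $N(-j)$. The self-intersection formula gives $c_2(N)=dH^2$, so
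$$0=c_2(N(-j))=(d-j\nu+j^2)H^2$$
on $\Sigma_j(o)$. Thus $d=j(\nu-j)$.

If $\nu-j\ge n$, then $n\nu-n^2-d=(n-j)(\nu-j-n)\ge0$ and Theorem~\ref{known}(1) applies. Otherwise $\nu\le2n-2$ and Theorem~\ref{known}(2) applies.
\end{proof}

\section{Sections of degree $n-1$ that do not extend}

In codimension 2 only the case $k=n-1$ remains. Here $Z_{k+1}(o)$ is a curve, and a section that does not extend restricts its components severely.

\begin{theorem}\label{boundary}
Let $X\subset\PP^{n+2}$ be smooth of dimension $n\ge3$, and suppose that $X$ is not $(n-1)$-normal. There is a ball $U\subset\PP^{n+2}\setminus X$ and a smooth family of components $\Gamma=\Gamma_o$ of the curves $Z_n(o)$, for $o\in U$, with the following properties. Set $\Sigma=\pi^{-1}(\Gamma)$ and $\gamma=\deg\cO_\Gamma(1)$.
\begin{enumerate}
\item $\Sigma$ is a smooth irreducible curve of degree $n\gamma$. As $o$ varies, the images of these curves are Zariski dense in $X$.
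\item The map $\Gamma\to\PP^{n+1}$ is unramified and birational onto its image. Its normal bundle is $N_\Gamma=\pi_*\cO_\Sigma(K+3H)$, and
$$\deg N_\Gamma=(K+3H)\cdot\Sigma-\tbinom n2\gamma.$$
\item There is a hypersurface of degree $n$ in $\PP^{n+1}$ that has multiplicity $m\ge2$ along $\Gamma$, and whose tangent cone at a general point of $\Gamma$ is $u_1^m+\dots+u_n^m=0$ for some independent linear forms $u_i$.
\item $2\deg N_\Gamma\le n^2\gamma$.
\end{enumerate}
\end{theorem}

We first set up the notation for the proof. Put $k=n-1$, and fix $s\in H^0(\cO_X(k))$ that is not the restriction of a form. By Proposition~\ref{fill} and Theorem~\ref{GPthm}, the $Z_n(o)$ form a smooth proper family of nonempty curves over a dense open subset of $\PP^{n+2}$. Restrict this family to a small ball $U$ of general points, and choose a connected component of the total space. Its fibers $\Gamma_o$ are connected.

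By Proposition-Definition~\ref{algebra}(3) the value
$$P(o):=s_{L,D}(o)$$
is the same for all $(L,D)\in\Gamma_o$. So $P$ is a holomorphic section of $\cO(k)$ on $U$. If $(L,D)\in\Gamma_o$, then $(L,D)\in\Gamma_{o'}$ for all $o'\in L$ near $o$. Therefore
\begin{equation}\label{online}
P|_L=s_{L,D}\quad\text{near }o.
\end{equation}

Call $(o,L)$ a \emph{good pair} if the scheme $D=L\cap X$ consists of $n$ reduced points $x_1,\dots,x_n$ and $(L,D)\in\Gamma_o$. By Theorem~\ref{GPthm} with $j=n$ and $j=n+1$, all but finitely many points of $\Gamma_o$ give good pairs. For a good pair, $L$ and the tangent space of $X$ at $x_i$ span a hyperplane $u_i=0$. The $u_i$ cut out the tangent space of $\Gamma_o$ in $\PP^{n+1}$, so they are linearly independent.

Choose affine coordinates $(t,z)$, with $z=(w,u_1,\dots,u_n)$, so that $o$ is the origin, $L$ is the $t$-axis, and $x_i=(t_i,0)$. The $t_i$ are distinct and nonzero. In this chart we regard sections of $\cO(k)$ as functions, and forms of degree $k$ as polynomials of degree at most $k$.

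The condition that a line $z=\alpha+\beta t$ close to $L$ meet $X$ near $x_i$ is a single analytic equation, with linear part $u_i(\alpha+\beta t_i)$. Hence the lines meeting $X$ near every $x_i$ form a manifold $\mathcal N$. Its tangent space at $L$ has the basis
\begin{equation}\label{basis}
\partial_w,\qquad t\,\partial_w,\qquad(t-t_i)\,\partial_{u_i}\quad(1\le i\le n).
\end{equation}
A line of $\mathcal N$ close to $L$, with a point on it close to $o$, is again a good pair. The projection to the $z$-coordinates identifies $T_{x_i}X$ with $\ker u_i$, and when $L$ moves with velocity $v=v(t)$ the point $x_i$ moves with velocity $v(t_i)$. By \eqref{basis}, the map $x_i:\mathcal N\to X$ is a submersion.

It follows that $P$ is not a form of degree $k$: by \eqref{online}, such a form would agree with $s$ on an open subset of $X$. Let $p_o$ be the unique form of degree $k$ such that $P-p_o$ vanishes to order at least $k+1=n$ at $o$. Let $G_o$ be the term of order $n$ in $P-p_o$. It is a form of degree $n$ on the space $\PP^{n+1}$ of lines through $o$. Since $P$ is not a polynomial of degree at most $k$, we may shrink $U$ so that $G_o\ne0$ for all $o\in U$.

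Let $m$ be the minimum, over all good pairs, of the order of vanishing of $P-p_o$ along the germ of $L$ at $o$. We have $m\ge1$ by \eqref{online}, and $m\le n$ because $G_o\ne0$. The minimum is attained on an open set of pairs. Shrinking $U$ again, we may assume that it is attained for some $L$ through each $o\in U$.

\begin{lemma}\label{taylor}
We have $m\ge2$. For every good pair there are constants $c_i$ such that
$$P-p_o\equiv\sum_{i=1}^nc_i\,\frac{t^{\,n-m}}{t-t_i}\,u_i^m\pmod{(z)^{m+1}}.$$
\end{lemma}

\begin{proof}
Let $R=\sum_{|a|=m}r_a(t)z^a$ be the part of $P-p_o$ of degree $m$ in $z$. Since $P-p_o$ has order $n$ at the origin, each $r_a$ is divisible by $t^{n-m}$.

Take an arc of lines $z=z_\epsilon(t)$ in $\mathcal N$, starting at $L$ with velocity $v$, and put $o_\epsilon=(0,z_\epsilon(0))$. By the minimality of $m$,
$$(P-p_{o_\epsilon})\bigl(t,\,z+z_\epsilon(t)\bigr)\in(z)^m$$
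for all small $\epsilon$. Differentiating at $\epsilon=0$ gives $\partial_v(P-p_o)-\dot p\in(z)^m$, where $\dot p$ is a polynomial of degree at most $n-1$. Comparing the parts of degree $m-1$ in $z$, we see that the coefficients of $\partial_vR$ are polynomials in $t$ of degree at most $n-m$.

We apply this to the vectors in \eqref{basis}. If $w$ divides $z^a$, then $t\,r_a$ is a polynomial of degree at most $n-m$ that is divisible by $t^{n-m+1}$, so $r_a=0$. If $u_i$ divides $z^a$, then $(t-t_i)r_a$ is a constant multiple of $t^{n-m}$. This can hold for two different values of $i$ only if $r_a=0$. The formula follows.

Now suppose that $m=1$, and move $L$ with velocity $v=(t-t_i)\partial_{u_i}$. By \eqref{online}, the restriction of $P-p_o$ to the moving line is a polynomial $q_\epsilon(t)$. Its value at the moving point $x_i(\epsilon)$ is $(s-p_o)(x_i(\epsilon))$. We have $q_0=0$, and $x_i$ has velocity $v(t_i)=0$, so $\dot q(t_i)=0$. But the formula just proved gives $\dot q=c_it^{n-1}$. Thus every $c_i$ is zero for every good pair, contrary to the definition of $m$.
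\end{proof}

\begin{proof}[Proof of Theorem~\ref{boundary}]
\noindent{\bf (1)} $\Sigma$ is smooth by Theorem~\ref{GPthm} and connected by Proposition-Definition~\ref{algebra}(3). The density holds because $x_1:\mathcal N\to X$ is a submersion.

\smallbreak\noindent{\bf (2)} By Theorem~\ref{GPthm} every divisor in $Z_{n+1}(o)$ is reduced. Hence $\lambda:\cO_\Sigma(n)\to N$ vanishes nowhere. As $\det N=\cO(K+(n+3)H)$, its cokernel is $\cO_\Sigma(K+3H)$. By Proposition-Definition~\ref{algebra}(4), the map $T_{B/\PP^{n+1}}|_\Gamma\to N_{\Gamma/B}$ is injective on each fiber, with cokernel $\pi_*\cO_\Sigma(K+3H)$. This says that $\Gamma\to\PP^{n+1}$ is unramified with the stated normal bundle. The map is injective on the points that give good pairs, so it is birational onto its image. The degree formula follows from $\deg\pi_*\cO_\Sigma=-\binom n2\gamma$.

\smallbreak\noindent{\bf (3)} By Lemma~\ref{taylor}, for every good pair
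$$G_o\equiv-t^{\,n-m}\sum_i(c_i/t_i)\,u_i^m\pmod{(z)^{m+1}}.$$
Fix $o$. Over the good points of $\Gamma$, the condition that $u_i^m$ have coefficient zero in this expansion of the fixed form $G_o$ is a Zariski closed condition on $(L,D,x_i)\in\Sigma$. It fails somewhere, because the minimum $m$ is attained. Since $\Sigma$ is irreducible, it holds at only finitely many points. So at a general point of $\Gamma$ all the $c_i$ are nonzero, and we may rescale the $u_i$.

\smallbreak\noindent{\bf (4)} The leading term of $G_o$ along $\Gamma$ is a section of $\operatorname{Sym}^m(N_\Gamma^*)\otimes\cO_\Gamma(n)$, and $N_\Gamma$ has rank $n$. The discriminant of a form of degree $m\ge2$ in $n$ variables has degree $\delta=n(m-1)^{n-1}$. By (3), the discriminant of our section is a nonzero section of $(\det N_\Gamma^*)^{m\delta/n}\otimes\cO_\Gamma(n\delta)$. Thus $\deg N_\Gamma\le n^2\gamma/m\le n^2\gamma/2$.
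\end{proof}

\begin{corollary}\label{high}
A smooth variety $X\subset\PP^{n+2}$ of dimension $n\ge4$ is $(n-1)$-normal.
\end{corollary}

\begin{proof}
Suppose not. Since $K+3H=(\nu-n)H$, parts (2) and (4) of Theorem~\ref{boundary} give
$$2(\nu-n)n\gamma-n(n-1)\gamma\le n^2\gamma.$$
Hence $\nu<2n$. By Theorem~\ref{known}(2), $X$ is a complete intersection, a contradiction.
\end{proof}

\section{Threefolds in $\PP^5$}\label{threefolds}

When $n=3$ the Picard group need not be generated by $H$. On the other hand, the hypersurface in Theorem~\ref{boundary} is then a cubic, and we can determine $\Gamma$.

\begin{theorem}\label{nine}
A smooth threefold $X\subset\PP^5$ that is not $2$-normal has degree at most $9$.
\end{theorem}

In the three lemmas that follow, $X$ is such a threefold, and $\Gamma$ and $\Sigma$ are as in Theorem~\ref{boundary}.

\begin{lemma}\label{types}
$\Gamma$ is embedded in $\PP^4$ as a line, a conic, or a rational normal quartic.
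\end{lemma}

\begin{proof}
These curves are smooth, so by Theorem~\ref{boundary}(2) it suffices to identify the image, which we also call $\Gamma$. Let $G$ be the cubic of Theorem~\ref{boundary}(3). If $m=3$, then $G=u_1^3+u_2^3+u_3^3$, whose singular locus is a line. So assume that $m=2$. Then the tangent cone of $G$ at a general point of $\Gamma$ is a quadric of rank 3.

If $\Gamma$ were a plane curve of degree at least 3, the partial derivatives of $G$ would vanish on its plane, and the tangent cone would have rank at most 2. If $\Gamma$ spanned a $\PP^3$, then $G$ would contain this $\PP^3$, since it contains every chord of $\Gamma$. Again the rank would be at most 2.

Finally, suppose that $\Gamma$ spans $\PP^4$. Then $G$ is irreducible, and a general hyperplane section is an irreducible cubic surface with $\gamma$ singular points that span $\PP^3$. The singular locus of an irreducible cubic surface is either a line or a set of at most 4 points. Thus $\gamma=4$.
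\end{proof}

\begin{lemma}\label{conic}
If $\Gamma$ is a conic, then $d\le9$.
\end{lemma}

\begin{proof}
The cone over $\Gamma$ with vertex $o$ spans a 3-plane $\Lambda$, and $\Sigma$ is embedded in $X\cap\Lambda$ as a curve of degree 6. From $\pi_*\cO_\Sigma=\cO_{\PP^1}\oplus\cO_{\PP^1}(-2)\oplus\cO_{\PP^1}(-4)$ we see that its genus is 4. Since $\deg N_\Gamma=8$, Theorem~\ref{boundary}(2) gives $K\cdot\Sigma=-4$. Hence $\deg N_{\Sigma/X}=10$.

At a good pair the independent forms $u_1,u_2,u_3$ cannot all vanish on $\Lambda$. So $\Lambda$ is transverse to $X$ at some point $x\in\Sigma$. A surface in $X\cap\Lambda$ would meet each good line of the cone, necessarily in a point of $\Sigma$. It would therefore contain $\Sigma$, contradicting transversality at $x$. Thus $X\cap\Lambda$ is a curve.

The hyperplanes containing $\Lambda$ now cut out a pencil on $X$ without fixed component. Its total space in $X\times\PP^1$ is integral, and $\{x\}\times\PP^1$ is a section passing through smooth points of the fibers. Hence a general member $S$ is integral, and it is smooth at $x$.

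Blow up $\Sigma$ in $X$, with exceptional divisor $E$. The strict transform $S'$ of $S$ has class $H-E$, and
$$H^2E=0,\qquad HE^2=-6,\qquad E^3=-10.$$
So $H^2S'=d$, $HES'=6$ and $E^2S'=4$. The Hodge index theorem on a resolution of $S'$ gives $4d\le36$.
\end{proof}

\begin{lemma}\label{notnef}
If $\Gamma$ is a line or a rational normal quartic, then $K+H$ is not nef.
\end{lemma}

\begin{proof}
The bundle $N_\Gamma$ is $\cO_{\PP^1}(1)^3$ in the first case and $\cO_{\PP^1}(6)^3$ in the second. In both cases Theorem~\ref{boundary}(2) gives
$$H^0(\cO_\Sigma(K+H))=H^0(N_\Gamma\otimes\cO_{\PP^4}(-2))=0.$$
This holds for all $o\in U$, because $\gamma$ is constant. The curves $\Sigma$ are dense in $X$, so $H^0(\cO_X(K+H))=0$. But by a theorem of H\"oring \cite{H}, if $A$ is an ample divisor on a smooth projective threefold and $K+A$ is nef, then $K+A$ has a nonzero section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nine}]
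By the lemmas we may assume that $K+H$ is not nef, and the rest is standard adjunction theory. There is an extremal ray whose curves $C$ satisfy $-K\cdot C>H\cdot C\ge1$. Mori's classification \cite{M} leaves the following possibilities.
\begin{itemize}
\item $X$ is a scroll in lines over a smooth surface. Ottaviani \cite{Ot} showed that then $d\in\{3,6,7,9\}$.
\item $X$ contains a plane $V$ with $N_{V/X}=\cO(-1)$; or $X$ is fibered over a curve, and the general fiber $V$ is a plane, a quadric or a Veronese surface. We compare $c_2(N)=dH^2$ with $c(N|_V)=c(N_{V/\PP^5})/c(N_{V/X})$. In these four cases we get $d=7$, $d=3$, $d=5$, and the impossible equation $4d=30$.
\item $X$ has Picard group generated by an ample class $A$, with $H=hA$, $-K=iA$ and $h<i$. If $h=1$, a smooth hyperplane section $S$ has $-K_S=(i-1)H$ ample, so $d\le K_S^2\le9$. If $h\ge2$, then $X$ is isomorphic to $\PP^3$ or a quadric, and $h^0(\cO_X(1))\ge10$. This contradicts the linear normality in Proposition~\ref{fill}.\qedhere
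\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The case $n=2$ is Severi's theorem \cite{Se}. For $n\ge3$, Proposition~\ref{fill} and Corollary~\ref{high} leave only $(n,k)=(3,2)$, and then $d\le9$ by Theorem~\ref{nine}.

The smooth threefolds of degree at most 9 in $\PP^5$ were classified by Okonek, Ionescu, and Beltrametti, Schneider and Sommese (\cite{Ok, I, BSS}; see \cite{DP} for an account with resolutions). They are arithmetically Cohen-Macaulay, except for the Palatini scrolls and the scrolls of degree 9 over a K3 surface. For the latter the only intermediate cohomology is $H^2(\cO_X)$, so they are 2-normal.
\end{proof}

\section{Sharpness of the results}

\begin{example}
The inequality in Theorem~\ref{filling} must be strict. A Palatini scroll has $k=2$ and $n=(k+1)(e-1)$, and its 3-secant lines fill $\PP^5$ by Proposition~\ref{fill}. The projected Severi varieties, with $(n,e)=(2,2),(4,3),(8,5),(16,9)$, show the same for $k=1$.
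\end{example}

\begin{example}
Smoothness is needed in Corollary~\ref{high}. For any $n\ge2$, a general map $\cO^{n+1}\to\Omega^1(2)$ on $\PP^{n+2}$ has cokernel $\cI_X(n+1)$, where $X$ has codimension 2. Thus $H^1(\cI_X(n-1))=\CC$. For $n=2$ and $n=3$ we get the two exceptions in Theorem~\ref{main}, while for $n\ge4$ the variety $X$ is singular.
\end{example}

\begin{example}
The list of exceptions grows if we allow $k=n$. An abelian surface of degree 10 in $\PP^4$ has $h^0(\cO_X(2))=20>15$, so it is not 2-normal.
\end{example}

\begin{thebibliography}{DMS}
\bibitem[AO]{AO} A. Alzati and G. Ottaviani, A linear bound on the $t$-normality of codimension two subvarieties of $\PP^n$, J. Reine Angew. Math. 409 (1990).
\bibitem[BSS]{BSS} M. Beltrametti, M. Schneider and A. J. Sommese, Threefolds of degree 9 and 10 in $\PP^5$, Math. Ann. 288 (1990).
\bibitem[B]{B} C. Brandigi, On quadratic and higher normality of small codimension projective varieties, preprint (2000).
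\bibitem[DP]{DP} W. Decker and S. Popescu, On surfaces in $\PP^4$ and 3-folds in $\PP^5$, London Math. Soc. Lecture Note Ser. 208 (1995).
\bibitem[DMS]{DMS} P. De Poi, E. Mezzetti and J. C. Sierra, On the quadratic normality and the triple curve of three-dimensional subvarieties of $\PP^5$, Adv. Geom. 10 (2010).
\bibitem[EHU]{EHU} D. Eisenbud, C. Huneke and B. Ulrich, Residual intersections and linear powers, arXiv preprint (2020).
\bibitem[GP]{GP} L. Gruson and C. Peskine, On the smooth locus of aligned Hilbert schemes, the $k$-secant lemma and the general projection theorem, Duke Math. J. 162 (2013).
\bibitem[HS]{HS} A. Holme and M. Schneider, A computer aided approach to codimension 2 subvarieties of $\PP_n$, $n\ge6$, J. Reine Angew. Math. 357 (1985).
\bibitem[H]{H} A. H\"oring, On a conjecture of Beltrametti and Sommese, J. Algebraic Geom. 21 (2012).
\bibitem[I]{I} P. Ionescu, Embedded projective varieties of small invariants III, Lecture Notes in Math. 1417 (1990).
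\bibitem[K]{K} S. Kwak, Smooth threefolds in $\PP^5$ without apparent triple or quadruple points and a quadruple-point formula, Math. Ann. 320 (2001).
\bibitem[L]{L} M. E. Larsen, On the topology of complex projective manifolds, Invent. Math. 19 (1973).
\bibitem[M]{M} S. Mori, Threefolds whose canonical bundles are not numerically effective, Ann. of Math. 116 (1982).
\bibitem[Ok]{Ok} C. Okonek, \"Uber 2-codimensionale Untermannigfaltigkeiten vom Grad 7 in $\PP^4$ und $\PP^5$, Math. Z. 187 (1984).
\bibitem[Ot]{Ot} G. Ottaviani, On 3-folds in $\PP^5$ which are scrolls, Ann. Scuola Norm. Sup. Pisa 19 (1992).
\bibitem[PLS]{PLS} T. Peternell, J. Le Potier and M. Schneider, Vanishing theorems, linear and quadratic normality, Invent. Math. 87 (1987).
\bibitem[R1]{R1} Z. Ran, On projective varieties of codimension 2, Invent. Math. 73 (1983).
\bibitem[R2]{R2} Z. Ran, Syst\`emes lin\'eaires complets de sections hypersurfaces sur les vari\'et\'es projectives de codimension 2, C. R. Acad. Sci. Paris 298 (1984).
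\bibitem[Sch]{Sch} M. Schneider, Vector bundles and low-codimensional submanifolds of projective space: a problem list, Banach Center Publ. 26 (1990).
\bibitem[Se]{Se} F. Severi, Intorno ai punti doppi impropri di una superficie generale dello spazio a quattro dimensioni, e a' suoi punti tripli apparenti, Rend. Circ. Mat. Palermo 15 (1901).
\bibitem[Z]{Z} F. L. Zak, Tangents and secants of algebraic varieties, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.
\end{thebibliography}

\end{document}
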